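# Hyperbolic cones and Liouville theorems for the fractional Laplacian under lower Ricci bounds

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $M$ be a complete manifold with nonnegative Ricci curvature and let $0<\gamma\le 1$. We show that $(-\Delta)^\gamma u=u^p$, in integral form, has no positive solution below the Sobolev exponent. At the Sobolev exponent a positive solution exists only on $\mathbb R^n$. No energy, decay or volume growth is assumed. As in Ketterer's cone theorem, we pass to a warped product over $M$ that inherits a Ricci bound. There a two-point maximum principle replaces the method of moving spheres. Together with the maximal diameter theorem, the same argument gives an Obata theorem for fractional conformal Laplacians.

**Contents.** 1. Introduction. 2. Preliminaries on Riesz potentials. 3. Warped products and the reflection inequality. 4. Proof of the main theorems.

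## 1 Introduction

The equation $-\Delta u=u^p$ is a basic test of how curvature controls nonlinear analysis. Gidas and Spruck [GS] proved that it has no positive solution on a complete $n$-manifold with $\mathrm{Ric}\ge0$ if $1\le p<\frac{n+2}{n-2}$. At the critical exponent, Caffarelli, Gidas and Spruck [CGS] classified the positive solutions on $\mathbb R^n$. One expects that no other manifold with $\mathrm{Ric}\geq 0$ carries such a solution. This was shown under decay or energy hypotheses by Fogagnolo, Malchiodi and Mazzieri [FMM] and by Catino and Monticelli [CM]. Without such hypotheses it was shown for $n=3$ in [CM], and for $n\le5$ by Ciraolo, Farina and Polvara [CFP]. The results on manifolds all rest on Bochner's formula.

For the fractional Laplacian the Euclidean theory is due to Chen, Li and Ou [CLO] and to Y.Y. Li [Li]. Their proofs use reflections and inversions, which a general manifold does not have. The Bochner method meets an obstacle too: even on $\mathbb R^n$, the fractional Laplacian satisfies no curvature-dimension inequality with finite dimension [SWZ].

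In this article we treat both problems by one method. Throughout, $n\ge2$, $0<\gamma\le1$, $n>2\gamma$, and
$$\alpha=\tfrac n2-\gamma,\qquad \beta=\tfrac n2+\gamma,\qquad p_*=\beta/\alpha .$$
Let $k_\sigma$ be the heat kernel of $M$, and put
$$G(x,z)=\frac1{\Gamma(\gamma)}\int_0^\infty k_\sigma(x,z)\,\sigma^{\gamma-1}d\sigma,\qquad If(x)=\int_MG(x,z)f(z)\,dz .$$
As in [CLO, Li], we take the equation $(-\Delta)^\gamma u=u^p$ in the integral form
$$u=I(u^p).\tag{1.1}$$
Our main results are the following.

**Theorem 1.1.** *Let $M$ be a complete connected $n$-manifold with $\mathrm{Ric}\ge0$. If $0<p<p_*$, then (1.1) has no positive smooth solution.*

**Theorem 1.2.** *Let $M$ be as in Theorem 1.1 and let $p=p_*$. If (1.1) has a positive smooth solution $u$, then $M$ is isometric to $\mathbb R^n$, and $u(x)=c\,(\lambda^2+|x-x_0|^2)^{-\alpha}$ for some $c,\lambda>0$ and $x_0\in\mathbb R^n$.*

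**Corollary 1.3.** *Let $n\ge3$. A complete connected $n$-manifold with $\mathrm{Ric}\ge0$ that carries a positive $C^2$ solution of $-\Delta u=u^{\frac{n+2}{n-2}}$ is isometric to $\mathbb R^n$.*

For $\gamma=1$, Theorem 1.1 is the theorem of Gidas and Spruck. To our knowledge both theorems are new for every $\gamma<1$, and we know of no earlier proof of Corollary 1.3 for $n\ge6$. Our argument does not cover $\gamma>1$.

**The Obata theorem.** Let $M$ be closed with $\mathrm{Ric}\ge n-1$. Define
$$P_\gamma=\frac{\Gamma(\mathcal B+\frac12+\gamma)}{\Gamma(\mathcal B+\frac12-\gamma)},\qquad \mathcal B=\sqrt{-\Delta+\tfrac{(n-1)^2}4}.$$
If $\mathrm{Ric}=(n-1)g$, this is the fractional conformal Laplacian [GZ, CG] of the Einstein filling $dr^2+\sinh^2r\,g$.

**Theorem 1.4.** *Let $M$ be a closed connected $n$-manifold with $\mathrm{Ric}\ge n-1$ that is not the unit sphere. Let $0<\gamma<1$, $0<p\le p_*$ and $\lambda>0$. Then every positive smooth solution of $P_\gamma u=\lambda u^p$ is constant.*

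So on such an Einstein manifold, the only conformal metrics with constant positive fractional curvature are the multiples of $g$. The corresponding statement of order two is due to Obata [O] and to Bidaut-Véron and Véron [BV]. For Einstein metrics, the statement of order four is due to Vétois [V].

**Outline of the proof.** Ketterer [K] showed that a cone inherits a lower Ricci bound from its fibre. He proved the maximal diameter theorem for the fibre by using structure that is present only on the cone. We follow this strategy with warped products of Ricci curvature at least $-n$. These carry a function $b$ with $\nabla^2b=b\,\bar g$, whatever the fibre is.

In hyperbolic space, the pairs of points exchanged by a suitable family of reflections satisfy an equation that involves only $b$ and the distance. This equation makes sense on the warped product. The Ricci bound gives a maximum principle on the set of such pairs (Lemma 3.2). It follows that $I$ preserves a sharp Harnack inequality (Theorem 3.4).

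Below the critical exponent, the equation improves the constant in this inequality, which is impossible. At the critical exponent, the pairs of points where equality holds define a conformal inversion of $M$. This forces the asymptotic volume ratio to be one.

Several ingredients are borrowed. We use the extension problem of [CS, ST, CG] and the reflection coupling of Kendall [Ke], in the analytic form of Andrews and Clutterbuck [AC]. The Harnack inequality is modelled on the moving spheres of Li and Zhu [LZ]. We also use the doubling argument of [PQS], and the variation of a dual potential from optimal transport with concave cost [GM].

**Plan of the paper.** Section 2 introduces the Harnack classes and collects kernel estimates. Section 3 constructs the warped products and proves the reflection inequality. Section 4 contains the proofs of the theorems.

## 2 Preliminaries on Riesz potentials

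### 2.1 Harnack classes

**Assumption 2.1.** Let $\kappa\in\{0,1\}$. The manifold $(M,g)$ is complete and connected, with $\mathrm{Ric}\ge(n-1)\kappa$. If $\kappa=1$, then $\operatorname{diam}M<\pi$.

By Cheng's maximal diameter theorem [Ch], the last condition excludes only the unit sphere.

Put $\ell(d)=d$ if $\kappa=0$, and $\ell(d)=2\sin(d/2)$ if $\kappa=1$. For $R>0$ define $J_R(d)\ge1$ and $\omega_R$ by
$$\sqrt{J_R}-\frac1{\sqrt{J_R}}=\frac{\ell(d)}R,\qquad \omega_R(d)=\log J_R(d)=2\operatorname{arsinh}\frac{\ell(d)}{2R}.$$
We write $J_R(x,y)=J_R(d(x,y))$.

**Definition 2.2.** For $a>0$, the class $\mathcal C_a(R)$ consists of the functions $v\ge0$ such that
$$v(y)\le J_R(x,y)^a\,v(x)\quad\text{for all }x,y\in M.$$

Since $\operatorname{arsinh}$ is concave on $[0,\infty)$,
$$\theta\,\omega_R\le\omega_{R/\theta}\qquad(0<\theta\le1).\tag{2.1}$$
If $\kappa=0$, then $\omega_R$ is strictly concave, hence strictly subadditive, and
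$$\max\{1+d/R,\ (d/R)^2\}\le J_R(d)\le(1+d/R)^2.\tag{2.2}$$

### 2.2 The Riesz kernel

In this subsection $\kappa=0$, and $c,C$ denote positive constants that depend only on $n$ and $\gamma$. Put
$$v_z(r)=\operatorname{vol}B(z,r),\qquad \Phi_z(r)=\int_r^\infty\frac{s^{2\gamma-1}}{v_z(s)}\,ds .$$
With $d=d(x,z)$, the Li–Yau estimates [LY, SC] state that
$$\frac{c\,e^{-Cd^2/\sigma}}{v_z(\sqrt\sigma)}\le k_\sigma(x,z),\qquad k_\sigma(x,z)+\sqrt\sigma\,|\nabla_xk_\sigma(x,z)|\le\frac{C\,e^{-cd^2/\sigma}}{v_z(\sqrt\sigma)} .$$
Hence $\Phi_z$ is finite if (1.1) has a positive solution. In that case we call $M$ *transient*.

Let $M$ be transient. Integration in $\sigma$ and the Bishop–Gromov inequality give
$$c\,\Phi_z(d)\le G(x,z)\le C\,\Phi_z(d),\qquad|\nabla_xG(x,z)|\le C\,\Phi_z(d)/d,\tag{2.3}$$
$$\Phi_z(\lambda r)\ge\lambda^{-2\alpha}\Phi_z(r)\quad(\lambda\ge1),\qquad \Phi_z(r)\ge c\,\frac{r^{2\gamma}}{v_z(r)}\ge c\,r^{-2\alpha}.\tag{2.4}$$
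The short-time asymptotics of the heat kernel give, for fixed $x$,
$$G(x,z)=(c_{n,\gamma}+o(1))\,d(x,z)^{-2\alpha}\quad\text{as }z\to x.\tag{2.5}$$

**Lemma 2.3.** *There is $c_0=c_0(n,\gamma)>0$ such that, for all $x,y,z$ with $d(y,z)\ge L>0$,*
$$G(y,z)\le J_{c_0L}(x,y)^\alpha\,G(x,z).$$

*Proof.* We may assume $L=d(y,z)$. Let $d=d(x,y)$. If $d\le L/2$, integrating the gradient bound along a geodesic gives $G(y,z)/G(x,z)\le e^{Cd/L}$. If $d\ge L/2$, then (2.3) and (2.4) bound this ratio by $C(d/L)^{2\alpha}$. By (2.2), both bounds are at most $J_{c_0L}(d)^\alpha$ when $c_0$ is small. ∎

## 3 Warped products and the reflection inequality

### 3.1 Hyperbolic warped products and cones

Let $M$ satisfy Assumption 2.1. Define $(H,\bar g)$ by $\bar g=dr^2+h(r)^2g$, where
$$h=e^r,\ r\in\mathbb R\quad(\kappa=0),\qquad h=\sinh r,\ r>0\quad(\kappa=1).$$
For $\kappa=1$ this is the hyperbolic cone over $M$ without its vertex. In both cases $h''=h$ and $h'^2-h^2=\kappa$. These are the equality cases of the conditions on the warping function in [K], for $K=-1$ and $K_F=\kappa$. Put $b=h'(r)$ and $t=1/b$.

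**Lemma 3.1.** *We have $\mathrm{Ric}_H\ge-n\bar g$ and $\nabla^2b=b\,\bar g$. The operator $\mathcal A=\Delta_H+\alpha\beta$ satisfies*
$$\mathcal A\,t^a=(a-\alpha)(a-\beta)\,t^a-\kappa\,a(a+1)\,t^{a+2}.\tag{3.1}$$

*Proof.* The warped product formulas give $\mathrm{Ric}_H(\partial_r,\cdot)=-n\,dr$. For $v$ tangent to $M$ they give
$$\mathrm{Ric}_H(v,v)=\mathrm{Ric}_M(v,v)-\big(hh''+(n-1)h'^2\big)g(v,v)\ge-nh^2g(v,v).$$
Moreover $\nabla^2b=h'''dr^2+h''h'h\,g=b\,\bar g$. Formula (3.1) follows from $\Delta_Hb=(n+1)b$, $|\nabla b|^2=b^2-\kappa$ and $\alpha+\beta=n$. ∎

We write points of $H$ as $(x,t)$ and regard $M$ as the boundary $\{t=0\}$. Let $X=(x,t)$, $Y=(y,\tau)$ and $d=d(x,y)$. These points are joined by a minimizing geodesic in the hyperbolic sector over a minimizing geodesic of $M$. It avoids the vertex, because $d<\pi$ when $\kappa=1$. The distance formula reads $4t\tau\sinh^2(d_H/2)=D^2$, where
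$$D^2=\begin{cases}d^2+(t-\tau)^2&\text{if }\kappa=0,\\ 2-2t\tau-2\sqrt{(1-t^2)(1-\tau^2)}\,\cos d&\text{if }\kappa=1.\end{cases}$$
In both cases $D^2=\ell(d)^2+O(t^2+\tau^2)$.

For $R>0$ put
$$\Psi(X,Y)=b(Y)-b(X)-\frac2R\sinh\frac{d_H(X,Y)}2 .$$
With $J=t/\tau$ we have
$$\Psi(X,Y)\ge0\iff D\le R\big(\sqrt J-1/\sqrt J\big).\tag{3.2}$$

### 3.2 A maximum principle for pairs of points

**Lemma 3.2.** *Let $X_0\ne Y_0$ and $\Psi(X_0,Y_0)\ge0$. Let $F_1$ be smooth near $Y_0$, and let $F_2$ be smooth near $X_0$. If $F_1(Y)-F_2(X)$ has a local maximum on $\{\Psi\ge0\}$ at $(X_0,Y_0)$, then*
$$\Delta_HF_1(Y_0)\le\Delta_HF_2(X_0).$$

*Proof.* The claim is clear if $\Psi(X_0,Y_0)>0$, so assume $\Psi(X_0,Y_0)=0$. Let $c:[-L,L]\to H$ be a minimizing unit speed geodesic from $X_0$ to $Y_0$. Choose a parallel orthonormal frame $e_0=c',e_1,\dots,e_n$ along $c$.

Since $\nabla^2b=b\bar g$, the functions $\langle\nabla b,e_i\rangle$, $i\ge1$, are constant along $c$. Also $b(c(s))=b_0\cosh s+b_1\sinh s$ with $b_0>0$. The equation $\Psi=0$ means $b_1=1/R$.

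For small $\xi\in T_{X_0}H$ and $\eta\in T_{Y_0}H$, let $W$ be the field along $c$ with end values $\xi,\eta$, whose tangential part is affine and whose normal part solves $W''=W$. In the definition of $\Psi(\exp\xi,\exp\eta)$, replace the distance by the length of $s\mapsto\exp_{c(s)}W(s)$. This gives a smooth function $\tilde\Psi\le\Psi$ that vanishes at $(X_0,Y_0)$. Its derivative in the direction $(0,e_0)$ is $b_0\sinh L>0$.

By the second-order Lagrange condition, there is $\mu\ge0$ such that
$$\nabla^2(F_1-F_2+\mu\tilde\Psi)\le0\quad\text{on }\ker d\tilde\Psi .\tag{3.3}$$
Consider the vectors $E_0=(-e_0,e_0)$ and $E_i=(e_i,e_i)$, $i\ge1$.

Along the geodesic with velocity $E_0$ we have $\tilde\Psi=2(b_1-1/R)\sinh(L+\varepsilon)=0$. So $d\tilde\Psi(E_0)=0$ and $\nabla^2\tilde\Psi(E_0,E_0)=0$.

Along the geodesic with velocity $E_i$ we have $b(Y)-b(X)=\frac2R\sinh L\cosh\varepsilon$, and the variation field is $W=\frac{\cosh s}{\cosh L}e_i$. The first variation of length vanishes, so $d\tilde\Psi(E_i)=0$. Let $q_i$ be the second variation of length. Since $\mathrm{Ric}_H\ge-n$,
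$$\sum_{i=1}^nq_i\le n\int_{-L}^L\frac{\sinh^2s+\cosh^2s}{\cosh^2L}\,ds=2n\tanh L .$$
Therefore
$$\sum_{i=1}^n\nabla^2\tilde\Psi(E_i,E_i)=\frac{2n}R\sinh L-\frac{\cosh L}R\sum_{i=1}^nq_i\ge0 .$$
Summing (3.3) over $E_0,\dots,E_n$ proves the lemma. ∎

### 3.3 Extension to the warped product

We consider two situations.

- **(a)** $\kappa=0$ and $M$ is transient. The function $f$ is positive and continuous, $f\le C(1+d(o,\cdot))^{-2\beta}$ for some $o\in M$ and $C>0$, and $u=If$.
- **(b)** $\kappa=1$, the function $u$ is positive and smooth, and $f=P_\gamma u$.

Let $\gamma<1$ and $c_\gamma=-\Gamma(-\gamma)/(4^\gamma\Gamma(\gamma))>0$. For $\kappa=0$ put $E=0$. For $\kappa=1$ put
$$E=t^{2\gamma}\,{}_2F_1\big(\tfrac\beta2,\tfrac{\beta+1}2;1+\gamma;t^2\big).$$
Applying (3.1) term by term gives $\mathcal A(t^\alpha E)=0$. For $\kappa=1$ we have $E>0$ and $E=t^{2\gamma}(1+O(t^2))$. Moreover $E\to\infty$ at the vertex $t=1$, because $1+\gamma-\beta-\frac12<0$.

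**Lemma 3.3.** *Let $\gamma<1$. In both situations there is a bounded smooth function $U\ge0$ on $H$, continuous up to $\{t=0\}$, such that $\mathcal A(t^\alpha U)=0$ and*
$$U(x,t)=u(x)-c_\gamma f(x)\,t^{2\gamma}+o(t^{2\gamma})\quad\text{for each }x.\tag{3.4}$$
*In situation (a), $U$ tends to $0$ at infinity in $M\times[0,\infty)$.*

*Proof.* **(a)** Put
$$U(x,t)=\frac1{\Gamma(\gamma)}\int_0^\infty e^{\sigma\Delta}f(x)\,\sigma^{\gamma-1}e^{-t^2/4\sigma}\,d\sigma .$$
The function $f$ is integrable. Splitting it at distance $\sqrt\sigma$ from $o$ gives
$$\|e^{\sigma\Delta}f\|_\infty\le C\big(\sigma^{-\beta}+v_o(\sqrt\sigma)^{-1}\big)\qquad(\sigma\ge1).\tag{3.5}$$
Each $e^{\sigma\Delta}f$ vanishes at infinity. By dominated convergence, $U$ is continuous and vanishes at infinity. Integration by parts in $\sigma$ gives
$$\mathcal A(t^\alpha U)=t^{\alpha+2}\Big(\Delta_MU+U_{tt}+\frac{1-2\gamma}tU_t\Big)=0 .$$
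Finally,
$$t^{-2\gamma}(U-u)=\frac1{\Gamma(\gamma)}\int_0^\infty e^{t^2\sigma\Delta}f\;\sigma^{\gamma-1}\big(e^{-1/4\sigma}-1\big)\,d\sigma\longrightarrow-c_\gamma f\quad\text{as }t\to0.$$

**(b)** Let $\phi$ be an eigenfunction of $-\Delta$ with eigenvalue $\lambda=\nu(\nu+n-1)$, $\nu\ge0$. Then $P_\gamma\phi=\mu_\nu\phi$, where $\mu_\nu=\Gamma(\nu+\beta)/\Gamma(\nu+\alpha)\le C(1+\lambda)$. In the variable $z=\sqrt{1-t^2}$, the equation $\mathcal A(t^\alpha U_\nu\phi)=0$ becomes
$$\big(z^n(1-z^2)^{1-\gamma}U_\nu'\big)'=z^n(1-z^2)^{-\gamma}\Big(\frac\lambda{z^2}+\alpha(\alpha+1)\Big)U_\nu .\tag{3.6}$$
Let $U_\nu$ be the multiple of the solution
$$z^\nu\,{}_2F_1\big(\tfrac{\nu+\alpha}2,\tfrac{\nu+\alpha+1}2;\nu+\tfrac{n+1}2;z^2\big)$$
that equals $1$ at $z=1$. It is increasing in $z$, so $0\le U_\nu\le1$. The connection formula at $z=1$ and the duplication formula for $\Gamma$ give
$$U_\nu=1-c_\gamma\mu_\nu t^{2\gamma}+O(t^2).$$
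Integrating (3.6) twice shows that the remainder is at most $C(1+\lambda)t^2$ for $t\le\frac12$, with $C$ independent of $\nu$.

The terms of the eigenfunction expansion of $u$ decay rapidly in the supremum norm. Summing the extensions of these terms defines $U$ and gives (3.4).

The function $U+\varepsilon E$ solves
$$\Delta_Hw+2\alpha\langle\nabla\log t,\nabla w\rangle=\alpha(\alpha+1)t^2w .$$
It is positive at $t=0$ and near the vertex, and the equation excludes a negative interior minimum. Letting $\varepsilon\to0$ gives $U\ge0$. ∎

### 3.4 Proof of the reflection inequality

**Theorem 3.4.** *Assume (a) with $0<\gamma\le1$, or (b) with $0<\gamma<1$. If $f\in\mathcal C_\beta(R)$, then $u\in\mathcal C_\alpha(R)$.*

*Proof.* **1.** Let $\gamma<1$. Suppose that $u(y)-J_R(x,y)^\alpha u(x)=3\lambda_0>0$ for some $x,y$.

Let $\mathcal P$ be the set of quadruples $(x,y,\tau,J)$ with $J\ge1$ and $0\le\tau\le\max(1,R)$, such that
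$$X=(x,J\tau),\qquad Y=(y,\tau)$$
lie in $H\cup\{t=0\}$ and satisfy $D\le R(\sqrt J-1/\sqrt J)$. If $J>1$, the upper bound on $\tau$ is automatically strict. On $\mathcal P$ consider
$$Z=U(Y)+\delta(\tau^{2\gamma}+\tau^2)-J^\alpha\big(U(X)+\varepsilon+\varepsilon E(X)\big).$$
We first choose $\delta>0$ small compared with $\lambda_0$, and then $\varepsilon>0$ small compared with $\delta$. In particular, we arrange that $\delta(\tau^{2\gamma}+\tau^2)<\lambda_0$ on $\mathcal P$ and that $\lambda:=\sup Z\ge2\lambda_0$.

The supremum is attained. Along a maximizing sequence $J$ is bounded, because of the term $\varepsilon J^\alpha$. If $\kappa=0$, then $Y$ stays in a compact set because $U$ vanishes at infinity, and hence so does $X$. If $\kappa=1$, the term $\varepsilon E$ keeps $X$, and hence $Y$, away from the vertex.

At a maximum point we have $J>1$. Indeed, $J=1$ implies $X=Y$, and then $Z<\lambda_0$.

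**2.** Suppose that $\tau>0$ at the maximum point. Put
$$F_1=t^\alpha U+\delta(t^\beta+t^{\alpha+2})-\lambda t^\alpha,\qquad F_2=t^\alpha(U+\varepsilon+\varepsilon E).$$
Then $F_1(Y)-F_2(X)=\tau^\alpha(Z-\lambda)$. By (3.2), this function has a local maximum on $\{\Psi\ge0\}$, with value $0$. Lemma 3.2 and (3.1) give
$$\mathcal AF_1(Y)\le\mathcal AF_2(X)\le0 .$$
On the other hand, (3.1) gives
$$\mathcal AF_1=4(1-\gamma)\delta\,t^{\alpha+2}+\kappa\Big(\lambda\alpha(\alpha+1)t^{\alpha+2}-\delta\beta(\beta+1)t^{\beta+2}-\delta(\alpha+2)(\alpha+3)t^{\alpha+4}\Big).$$
This is positive, since $t<1$ when $\kappa=1$ and $\delta$ is small compared with $\lambda_0$. We have reached a contradiction.

**3.** Suppose that $\tau=0$ at the maximum point. There $Z$ is strictly decreasing in $J$, so $J=J_R(x,y)$. For a suitable constant $C$ and small $\tau>0$, the point $(x,y,\tau,J+C\tau^2)$ lies in $\mathcal P$. By (3.4) and $\alpha+2\gamma=\beta$, the value of $Z$ at this point is
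$$\lambda+\tau^{2\gamma}\Big(\delta+c_\gamma\big(J^\beta f(x)-f(y)\big)-\kappa\varepsilon J^\beta\Big)+o(\tau^{2\gamma}).$$
Here $J^\beta f(x)\ge f(y)$ by hypothesis. If $\kappa=1$, then $J\le J_R(\pi)$, so $\varepsilon J^\beta<\delta$ by the choice of $\varepsilon$. Hence the value exceeds $\lambda$ for small $\tau$, which is again a contradiction.

**4.** Let $\gamma=1$ and $\kappa=0$, so that $n\ge3$. For $\frac12\le\gamma'<1$, apply the result of order $\gamma'$ to $f^{(n+2\gamma')/(n+2)}$. This function satisfies the hypotheses for that order. The bound (3.5) holds for it uniformly in $\gamma'$, with $\beta$ replaced by $\frac{n+1}2$. So the potentials converge pointwise to $u$ as $\gamma'\to1$. ∎

## 4 Proof of the main theorems

### 4.1 The Harnack radius

In Sections 4.1–4.3 we have $\kappa=0$, and $u$ is a positive smooth solution of (1.1) with $0<p\le p_*$. Put $f=u^p$. Since $\int G(x,z)\,dz=\infty$, we have $\inf u=0$. In particular $M$ is not compact.

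Let $\rho(y)$ be the largest $R$ such that
$$u(y)\le J_R(x,y)^\alpha u(x)\quad\text{for all }x\in M.$$
It is finite, because $u$ has no minimum.

**Lemma 4.1.** *The function $\rho$ is positive and lower semicontinuous. For all $\theta\in(0,1)$ and $A>0$ there is a point $y_0$ such that $\rho\ge\theta\rho(y_0)$ on $\bar B(y_0,A\rho(y_0))$.*

*Proof.* Put $\varphi=u^{-1/\alpha}$. By (2.3) and (2.4), $\varphi\le C(1+d(o,\cdot))^2$. By the definition of $J_R$,
$$\frac1{\rho(y)}=\sup_{x\ne y}\Lambda(x,y),\qquad\Lambda(x,y)=\frac1{d(x,y)}\Big(\sqrt{\frac{\varphi(x)}{\varphi(y)}}-\sqrt{\frac{\varphi(y)}{\varphi(x)}}\Big).$$
This is finite, since $\varphi$ is smooth and grows at most quadratically.

Let $y_j\to y$, and let $x_j$ satisfy $\Lambda(x_j,y_j)>0$. If $x_j\to y$, then
$$\limsup\Lambda(x_j,y_j)\le|\nabla\log\varphi|(y)\le1/\rho(y).$$
If the $x_j$ stay away from $y$, the growth bound gives $\Lambda(x_j,y_j)-\Lambda(x_j,y)\to0$. So $1/\rho$ is upper semicontinuous.

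If the last assertion failed, we could choose points with $\rho(y_{j+1})<\theta\rho(y_j)$ and $d(y_j,y_{j+1})\le A\rho(y_j)$. They would converge to a point where $\rho=0$. ∎

**Lemma 4.2.** *Suppose that $\rho\ge R$ on $B=\bar B(y,L)$. Put $R'=Rp_*/p$ and*
$$f_B(x)=\max_{z\in B}f(z)\,J_{R'}(x,z)^{-\beta}.$$
*Then $f_B\le f$, with equality on $B$. The functions $u_1=If_B$ and $u_2=I(f-f_B)$ satisfy*
$$u_1\in\mathcal C_\alpha(R'),\qquad u_2(y)\le J_{c_0L}(x,y)^\alpha u_2(x)\quad\text{for all }x .$$

*Proof.* For $z\in B$, (2.1) gives
$$f(z)\le J_R(x,z)^{p\alpha}f(x)\le J_{R'}(x,z)^\beta f(x).$$
This proves the first assertion. Since $\omega_{R'}$ is subadditive, $f_B\in\mathcal C_\beta(R')$. By (2.2), $f_B$ has the decay required in (a). Theorem 3.4 gives the claim for $u_1$, and Lemma 2.3 gives the claim for $u_2$. ∎

### 4.2 Proof of the Liouville theorem

*Proof of Theorem 1.1.* Choose $\theta\in(p/p_*,1)$ and $A=2/c_0$, and let $y_0$ be given by Lemma 4.1. Apply Lemma 4.2 with $R=\theta\rho(y_0)$ and $L=A\rho(y_0)$. Adding the inequalities for $u_1$ and $u_2$ at $y_0$ gives
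$$\rho(y_0)\ge\min\{\theta p_*/p,\ 2\}\,\rho(y_0)>\rho(y_0).$$
This is a contradiction. ∎

### 4.3 Proof of the classification theorem

*Proof of Theorem 1.2.* Now $p=p_*$. We may rescale the metric, since (1.1) is then restored by multiplying $u$ by a constant. Fix $L=2/c_0$. For $\frac12\le\theta\le1$, we call $y$ a *$\theta$-peak* if $\rho(y)\le1$ and $\rho\ge\theta$ on $\bar B(y,L)$. In steps 1 and 2, the constants $c,C$ depend only on $n$ and $\gamma$.

**1.** Let $y$ be a $\theta$-peak, and decompose $u$ by Lemma 4.2 with $R=\theta$. We claim that
$$u_2(y)\le C(1-\theta)\,u(y).\tag{4.1}$$
Put $m=u_2(y)/u(y)$. For every $x$,
$$u(x)/u(y)\ge(1-m)J_\theta(x,y)^{-\alpha}+m\,J_2(x,y)^{-\alpha}.$$
We have
$$\partial_RJ_R^{-\alpha}=\frac{2\alpha}R\tanh\Big(\frac{\omega_R}2\Big)J_R^{-\alpha}.$$
For $R\in[\frac12,2]$ this is comparable, uniformly in $d$, to its value $k(d)$ at $R=1$. Hence
$$u(x)/u(y)\ge J_1^{-\alpha}+\big(cm-C(1-\theta)\big)k .$$
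If the bracket were positive, the right side would be at least $J_R^{-\alpha}$ for some $R>1$ independent of $x$. This would contradict $\rho(y)\le1$, so (4.1) holds.

**2.** We claim that there are $A>0$ and $\theta\in[\frac12,1)$, depending only on $n$ and $\gamma$, such that no two $\theta$-peaks have distance in $[A,A+L]$.

Let $y,y'$ be two such peaks, with $f(y')\ge f(y)$. Use the decomposition at $y$, so that $B=\bar B(y,L)$. Since $\rho\ge\frac12$ on $B$ and at $y'$,
$$f_B\le Cf(y)\,(1+d(y,\cdot))^{-2\beta}\quad\text{on }M,\qquad f\ge cf(y)\quad\text{on }B(y',1).$$
Fix $A$ so large that $f-f_B\ge\frac c2f(y)$ on $B(y',1)$. By (2.3), (2.4) and volume doubling,
$$u_2(y)\ge c(A)\,f(y)\,v_y(1)\Phi_y(1).$$
To bound $u_1(y)$, we use
$$\int_{B(y,1)}\Phi_y(d(y,z))\,dz=v_y(1)\Phi_y(1)+\frac1{2\gamma},\qquad v_y(1)\Phi_y(1)\ge c,\qquad 2\beta>n .$$
These give
$$u_1(y)\le Cf(y)\,v_y(1)\Phi_y(1).$$
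So $u_2(y)/u(y)$ has a positive lower bound that does not depend on $\theta$. This contradicts (4.1) if $\theta$ is close to $1$, and the claim follows.

Now apply Lemma 4.1 with this $\theta$ and with $A+2L$, and rescale so that $\rho(y_0)=1$. Every point of $\bar B(y_0,A+L)$ with $\rho\le1$ is a $\theta$-peak, and so lies in $B(y_0,A)$. Let $y_1$ minimize $\rho$ on $\bar B(y_0,A+L)$. Then $y_1\in B(y_0,A)$, and $y_1$ minimizes $\rho$ on $\bar B(y_1,L)$.

Rescale again so that $\rho(y_1)=1$. Then $y_1$ is a $1$-peak, and (4.1) gives $u_2(y_1)=0$. Thus $f=f_B$ on $M$, where $B=\bar B(y_1,L)$. With $\psi=-\frac1\alpha\log u$ and $\omega=\omega_1$, this says that
$$\psi(x)=\min_{y\in B}\big[\psi(y)+\omega(d(x,y))\big]\quad\text{for all }x\in M.\tag{4.2}$$
In particular, $\psi(x)-\psi(y)\le\omega(d(x,y))$ for all $x,y$.

**3.** Call an ordered pair $(x,y)$ with $x\neq y$ *tight* if equality holds in the last inequality. By strict subadditivity, $(x,y)$ and $(y,z)$ cannot both be tight.

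Let $(x,y)$ be tight, and let $c:[0,d]\to M$ be a minimizing unit speed geodesic from $y$ to $x$. The first variation formula gives
$$\nabla\psi(y)=\omega'(d)\,c'(0),\qquad\nabla\psi(x)=\omega'(d)\,c'(d),$$
where, with $J=J_1(d)$,
$$\omega'(d)=\frac1{\sqrt{1+d^2/4}}=\frac2{\sqrt J+1/\sqrt J}.\tag{4.3}$$
So each point of a tight pair determines the other: $y=T(x)$ and $x=S(y)$, where
$$T=\exp\Big(-\bar d\,\frac{\nabla\psi}{|\nabla\psi|}\Big),\qquad S=\exp\Big(\bar d\,\frac{\nabla\psi}{|\nabla\psi|}\Big),\qquad \bar d=2\sqrt{|\nabla\psi|^{-2}-1}.$$
Both maps are smooth on $\{0<|\nabla\psi|<1\}$.

Put $\Omega=M\setminus B$. By (4.2), the pair $(x,Tx)$ is tight for every $x\in\Omega$, and $Tx\in B$. Since $S\circ T=\mathrm{id}$ on $\Omega$, the map $T$ is a diffeomorphism of $\Omega$ onto an open subset of $B$. Write $J(x)=J_1(x,Tx)$. Then
$$u(Tx)=J(x)^\alpha u(x),\qquad f(Tx)=J(x)^\beta f(x).$$

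**4.** We show that $T$ is conformal. Fix $x'\in\Omega$, and put
$$K(z)=J(x')^\alpha G(x',z)-G(Tx',z).$$
Then $\int Kf=0$. By Theorem 3.4, $\int K\tilde f\ge0$ for every $\tilde f\in\mathcal C_\beta(1)$ that is comparable to $f$.

Let $\chi\in C_c(\Omega)$. Put $\tilde\chi=\chi\circ S$ on $T(\Omega)$ and $\tilde\chi=0$ elsewhere. Define
$$\psi_\varepsilon(z)=\min_{y\in B}\big[\psi(y)+\varepsilon\tilde\chi(y)+\omega(d(z,y))\big].$$
Then $e^{-\beta\psi_\varepsilon}\in\mathcal C_\beta(1)$ and $|\psi_\varepsilon-\psi|\le|\varepsilon|\sup|\chi|$. The minimizers at $\varepsilon=0$ are as follows.

- If $z\in\Omega$, the only minimizer is $Tz$.
- If $z\in T(\Omega)$, the only minimizer is $z$.
- In all other cases no minimizer lies in $T(\Omega)$. Indeed, if $(z,y)$ is tight and $y\in T(\Omega)$, then $z=S(y)\in\Omega$.

Hence $\partial_\varepsilon\psi_\varepsilon|_{\varepsilon=0}=\chi+\tilde\chi$ at every point. The function $\varepsilon\mapsto\int Ke^{-\beta\psi_\varepsilon}$ has a minimum at $\varepsilon=0$. By dominated convergence,
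$$\int Kf\,(\chi+\tilde\chi)=0 .$$
Since $\chi$ is arbitrary, a change of variables gives, for $x\in\Omega\setminus\{x'\}$,
$$J(x')^\alpha G(x',x)-G(Tx',x)=J(x)^\beta\,|\det DT(x)|\,\big[G(Tx',Tx)-J(x')^\alpha G(x',Tx)\big].\tag{4.4}$$

Let $x\to x'$ in the direction of a unit vector $e$. By (2.5), we obtain at $x'$
$$J^\alpha=J^\beta\,|\det DT|\,|DT\,e|^{-2\alpha}.$$
So $|DT\,e|$ does not depend on $e$. Since $n-2\alpha=\beta-\alpha>0$, it follows that
$$|DT\,e|=J^{-1}\quad\text{for all unit vectors }e.\tag{4.5}$$
In particular, $J^\beta|\det DT|=J^{-\alpha}$. Multiply (4.4) by $J(x)^\alpha$, and add the same identity with $x$ and $x'$ interchanged. The mixed terms cancel, and we get
$$G(Tx',Tx)=J(x')^\alpha J(x)^\alpha\,G(x',x).\tag{4.6}$$

**5.** We compute the asymptotic volume ratio. We have $d(x,Tx)\le\sqrt{J(x)}$, and $J(x)\to\infty$ as $x\to\infty$. Thus
$$d(x,x')\le\sqrt{J(x)}+\sqrt{J(x')}+\operatorname{diam}B .$$
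By (2.3), (2.4) and (4.6), $G(Tx',Tx)\to\infty$ when $x$ and $x'$ both tend to infinity. Since $G$ is bounded on $B\times B$ away from the diagonal, $Tx$ converges to a point $y_\infty$ as $x\to\infty$. By (4.3), $\nabla\psi(y_\infty)=0$.

Let $N$ be a small punctured ball around $y_\infty$. It is connected because $n\geq2$. The set $T(\Omega)\cap N$ is open and nonempty. We check that it is closed in $N$. Suppose $Tx_j\to y\in N$. Then $(x_j)$ is bounded, since $y\neq y_\infty$. Since $|\nabla\psi|$ is small on $N$, (4.3) keeps $x_j$ at distance at least $1$ from $B$. So a subsequence converges in $\Omega$, and $y\in T(\Omega)$. Therefore $N\subset T(\Omega)$.

Put $q=(J\circ S)^{-1/2}$ on $N$. By (4.3), $q\to0$ at $y_\infty$. Differentiating $\log J=\psi-\psi\circ T$, and using (4.3) and (4.5), we get
$$|\nabla\log J|=2J^{-1/2}\big(1+O(J^{-1})\big).$$
By (4.5) again, $|\nabla q|=1+O(q^2)$. Integrating along geodesics from $y_\infty$ gives an upper bound for $q$. Following the descending gradient flow of $q$, which must end at $y_\infty$, gives a lower bound. Together they yield
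$$q(y)=(1+o(1))\,d(y,y_\infty)\quad\text{as }y\to y_\infty .$$

The map $S$ is injective on $N$, has Jacobian $q^{-2n}$, and satisfies $d(Sy,y)\le1/q(y)$. Hence, for every $\varepsilon>0$ and all large $r$,
$$\operatorname{vol}B(y_\infty,r)\ge\int_{N\cap\{q\ge(1+\varepsilon)/r\}}q^{-2n}=(1+o(1))\,\operatorname{vol}B^{\mathbb R^n}\Big(0,\frac r{1+\varepsilon}\Big).$$
So the asymptotic volume ratio is at least $1$. The equality case of the Bishop–Gromov inequality shows that $M$ is isometric to $\mathbb R^n$. On $\mathbb R^n$, the positive solutions of (1.1) with $p=p_*$ have the stated form by [CLO, Li]. ∎

*Proof of Corollary 1.3.* The solution is smooth, positive and superharmonic. By the Riesz decomposition, $u=I(u^{p_*})+w$ with $\gamma=1$ and $w\ge0$ harmonic. By Yau's Liouville theorem, $w$ is constant. If $w>0$, then $I(u^{p_*})=\infty$. So $w=0$, and Theorem 1.2 applies. ∎

### 4.4 Proof of the Obata theorem

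*Proof of Theorem 1.4.* By Cheng's theorem, $\operatorname{diam}M<\pi$. So Assumption 2.1 holds with $\kappa=1$. Suppose that $u$ is not constant. Let $R\in(0,\infty)$ be the largest number with $u\in\mathcal C_\alpha(R)$, and put $f=\lambda u^p$.

**1.** By (2.1), $f\in\mathcal C_\beta(Rp_*/p)$. Theorem 3.4 gives $u\in\mathcal C_\alpha(Rp_*/p)$. This is a contradiction if $p<p_*$.

**2.** Let $p=p_*$, and put $\psi=-\frac1\alpha\log u$. The ratio
$$Q(x,y)=\frac{|\psi(x)-\psi(y)|}{\omega_R(d(x,y))}$$
extends continuously to the compactification of $M\times M\setminus\mathrm{diag}$ by the unit tangent bundle. Its value at a unit vector $e$ is $R\,|d\psi(e)|$. By (2.1) and the choice of $R$, $\max Q=1$.

Let $\mathcal T\subset M$ be the set of points that belong to a pair with $Q=1$, or are the base point of a unit vector with $Q=1$. It is compact and nonempty. At a point of such a pair, $|\nabla\psi|\ge\omega_R'(d)$. This is positive because $d\le\operatorname{diam}M<\pi$. So $\mathcal T$ contains no critical point of $\psi$, and the open set $O=M\setminus\mathcal T$ is nonempty.

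Choose a small geodesic ball in $O$ whose boundary contains a point $z_0\in\mathcal T$. Define a linear functional $\mathcal L$ in one of two ways.

- If $z_0$ belongs to a pair with $\psi(x)-\psi(y)=\omega_R(d(x,y))$, put $\mathcal Lv=J_R(x,y)^\alpha v(x)-v(y)$.
- Otherwise, choose a unit vector $e$ at $z_0$ with $d\psi(e)=1/R$, and put $\mathcal Lv=\frac\alpha Rv(z_0)+dv(e)$.

In both cases $\mathcal Lu=0$, and $\mathcal Lv\ge0$ for every smooth $v\in\mathcal C_\alpha(R)$.

**3.** Let $\chi\in C_c^\infty(O)$. On pairs with a point in $\operatorname{supp}\chi$, the ratio $Q$ is bounded away from $1$. So $fe^{\varepsilon\chi}\in\mathcal C_\beta(R)$ for small $|\varepsilon|$. For such $\varepsilon$, the function $P_\gamma^{-1}(fe^{\varepsilon\chi})$ is smooth and positive, and it lies in $\mathcal C_\alpha(R)$ by Theorem 3.4. Differentiating at $\varepsilon=0$ gives
$$\mathcal L\,P_\gamma^{-1}(f\chi)=0 .$$
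Let $\mathcal G$ be the kernel of $P_\gamma^{-1}$. Since $\chi$ is arbitrary, $\mathcal L\,\mathcal G(\cdot,z)=0$ for all $z\in O$.

By [St], $P_\gamma^{-1}$ is a classical pseudodifferential operator with principal symbol $|\xi|^{-2\gamma}$. Hence $\mathcal G$ is smooth off the diagonal. Near the diagonal it is asymptotic to $c_{n,\gamma}d^{-2\alpha}$, and this asymptotic relation may be differentiated. The chosen ball contains an open cone of directions at $z_0$. So in both cases $\mathcal L\,\mathcal G(\cdot,z)$ is unbounded as $z\to z_0$ within the ball. This is a contradiction. ∎
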